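\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Remark}{Remark}
\newtheorem*{Claim}{Claim}
\newtheorem*{Question}{Question}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Sing{\operatorname{Sing}}
\def\supp{\operatorname{supp}}
\def\tr{\operatorname{tr}}

\begin{document}

\title{On the zeta function of star flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the zeta function of every $C^\infty$ star vector field on a closed 3-manifold extends meromorphically to the half-plane $\Re s>0$. Singularities are allowed and no genericity is assumed. The same holds for the classical Lorenz attractor. We also prove that the half-plane is optimal: for a $C^\infty$ generic geometric Lorenz attractor, the imaginary axis is a natural boundary. Thus Smale's question on continuation to the whole plane, which has a positive answer for Axiom A flows, has a negative answer for star flows.
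\end{abstract}

\section{Introduction}

Let $M$ be a closed $C^\infty$ Riemannian manifold, and let ${\cal X}^r(M)$ be the space of $C^r$ vector fields with the $C^r$ topology. For a vector field $X$ we write $\phi_t$ for its flow, $\Phi_t$ for the derivative of $\phi_t$, and $\Sing(X)$ for the set of its zeros. The least period of a periodic orbit $\gamma$ is $\pi(\gamma)$. Singularities and periodic orbits are the {\em critical elements}. One calls $X$ a {\em star vector field} if all critical elements of all vector fields $C^1$ close to $X$ are hyperbolic.

A compact invariant set $\Lambda$ is {\em isolated} if $\Lambda=\bigcap_{t\in\RR}\phi_t(U)$ for some compact neighborhood $U$ of $\Lambda$. Its {\em zeta function} is
$$
\zeta_\Lambda(s)=\prod_{\gamma\subset\Lambda}\bigl(1-e^{-s\pi(\gamma)}\bigr)^{-1},
$$
where $\gamma$ runs over the periodic orbits. For $\Lambda=M$ we write $\zeta_X$.

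Liao and Ma\~n\'e singled out the star condition in their work on the stability conjecture. For flows without singularities it is equivalent to Axiom A with no cycles, by Gan and Wen \cite{GaW06}. With singularities it is strictly weaker, and the basic example is the Lorenz attractor \cite{ABS77,GuW79,Tuc02}. What replaces hyperbolicity in that example is the following notion of Morales, P\'acifico and Pujals \cite{MPP04}, which we state in dimension three.

\begin{Definition}
A compact invariant set $\Lambda$ whose singularities are hyperbolic is {\em singular hyperbolic} if, for $X$ or for $-X$, there is a $\Phi_t$-invariant dominated splitting $T_\Lambda M=E^{ss}\oplus E^{cu}$ such that the line bundle $E^{ss}$ is uniformly contracted and area in $E^{cu}$ is uniformly expanded.
\end{Definition}

Shi, Gan and Wen \cite{SGW14} showed that the Lyapunov stable classes of generic star flows have such a structure in every dimension. Bonatti and da Luz \cite{BdL21} then found the structure that describes an open and dense set of star flows. These results make star flows the singular counterpart of Axiom A flows, and one would like to know how much of Smale's theory carries over. Equilibrium states are studied in \cite{PYY25,LiL26}, and the growth of the number of periodic orbits in \cite{PYYZ26,MRW26}.

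The star condition is a condition on periodic orbits, and Smale's main question about the periodic orbits of an Axiom A flow was whether the zeta function extends meromorphically to $\CC$ \cite{Sma67}. This can fail in low regularity \cite{Pol86}. It was proved for analytic flows by Ruelle, Rugh and Fried \cite{Rue76,Rug96,Fri95}. For $C^\infty$ Anosov flows it is due to Giulietti, Liverani and Pollicott \cite{GLP13} (see also \cite{DyZ16}), and for $C^\infty$ Axiom A flows to Dyatlov and Guillarmou \cite{DyG18} (see \cite{BWS21} for the nonorientable case). Together with \cite{GaW06}, this settles the question for nonsingular star flows and leaves the following.

\begin{Question}
How far does the zeta function of a $C^\infty$ star flow with singularities extend?
\end{Question}

For the Lorenz attractor, Williams \cite{Wil79} studied a combinatorial zeta function, which counts returns to a cross-section. Related series for piecewise linear interval maps are treated in \cite{HoK84}, and can have a natural boundary \cite{FLP94}. The true periods are harder to handle. The return time and the derivative of the return map are unbounded, the stable foliation need not be smooth, and in general there is no finite Markov partition.

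In this paper we answer the question in dimension three.

\begin{ThmA}
Let $X$ be a $C^\infty$ star vector field on a closed 3-manifold. Then $\zeta_X(s)$ converges for $\Re s$ large and extends meromorphically to the half-plane $\Re s>0$.
\end{ThmA}

\begin{Remark}
Theorem A concerns every star vector field. We do not assume that its chain recurrent set is singular hyperbolic, that it has finitely many classes, or that the singularities in a class have the same index.
\end{Remark}

The same proof gives a local statement.

\begin{ThmB}
Let $\Lambda$ be an isolated singular hyperbolic set of a $C^\infty$ vector field on a 3-manifold. Then $\zeta_\Lambda$ extends meromorphically to $\Re s>0$. In particular this holds for the attractor of the Lorenz equations with the classical parameters $(10,28,8/3)$.
\end{ThmB}

The next theorem shows that the half-plane cannot be enlarged. We say that the imaginary axis is a {\em natural boundary} for a function on $\Re s>0$ if the function has no meromorphic continuation through any point of that axis.

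\begin{ThmC}
Let ${\cal L}\subset{\cal X}^\infty(M^3)$ be the open set of vector fields that have a geometric Lorenz attractor $\Lambda$ in a given trapping region. For every $X$ in a dense $G_\delta$ subset of ${\cal L}$, the imaginary axis is a natural boundary for $\zeta_\Lambda$.
\end{ThmC}

Hence Smale's question has a negative answer for star flows, and the counterexamples are locally generic.

\begin{ThmD}
Every closed 3-manifold carries a nonempty $C^\infty$ open set of star vector fields in which, generically, the imaginary axis is a natural boundary for $\zeta_X$.
\end{ThmD}

\begin{Remark}
Theorem C does not decide the question for the Lorenz equations themselves. We also do not know the correct half-plane in dimension four or more. The counting argument of Section 4 needs the stable and unstable bundles of the periodic orbits to be one-dimensional.
\end{Remark}

To prove Theorem A we cut each periodic orbit, by a random rule that depends smoothly on the orbit, into quasi-hyperbolic arcs in the sense of Liao. These arcs fall into countably many smooth families, whose number grows at an arbitrarily small exponential rate. The zeta function then becomes a ratio of Fredholm determinants. To prove Theorem C we treat time changes as complex parameters. Theorems of Hartogs type carry a hypothetical continuation to a parameter at which only the orbits near a homoclinic loop remain, and their periods are too sparse to allow a continuation.

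Several tools are borrowed. The scaled metric and the quasi-hyperbolic arcs are Liao's, and the rescaling in Lemma \ref{Lem:branch} follows Gan \cite{Gan02}. The mixed coordinates come from Rugh, Fried and Kitaev \cite{Rug96,Fri95,Kit99}. The splitting of a transfer operator into a traceless part and a nuclear part comes from Baladi and Tsujii \cite{BaT08}, and the alternating product of determinants from Ruelle \cite{Rue76}.

In Section 3 we deduce Theorems A--D from two technical results. The first is proved in Sections 4 and 5, and the second in Section 6.

\section{Preliminaries}

From now on $\dim M=3$ and all vector fields are $C^\infty$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{The linear Poincar\'e flow and the scaled metric}

The {\em linear Poincar\'e flow} $\psi_t$ is the flow induced by $\Phi_t$ on the normal bundle of $X$ over $M\setminus\Sing(X)$. Over a periodic saddle this bundle splits into two invariant line bundles $N^s\oplus N^u$.

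\begin{Definition}
An isolated set $\Lambda$ is {\em admissible} if its critical elements are hyperbolic, it contains only finitely many periodic sinks and sources, and there are $C,\eta>0$ such that on every periodic saddle $\gamma\subset\Lambda$,
\begin{equation}\label{Eq:dom}
\|\psi_t|_{N^s(x)}\|\le Ce^{-2\eta t}\|\psi_t|_{N^u(x)}\|\qquad(x\in\gamma,\ t\ge0),
\end{equation}
\begin{equation}\label{Eq:period}
\|\psi_{\pi(\gamma)}|_{N^s}\|\le e^{-\eta\pi(\gamma)},\qquad \|\psi_{\pi(\gamma)}|_{N^u}\|\ge e^{\eta\pi(\gamma)}.
\end{equation}
\end{Definition}

\begin{Lemma}\label{Lem:admissible}
If $X$ is a star vector field, then $M$ is admissible. Every isolated singular hyperbolic set is admissible.
\end{Lemma}

\begin{proof}
Liao proved that a star vector field satisfies (\ref{Eq:dom}) and (\ref{Eq:period}) on all periodic orbits of large period \cite{Lia79}, and that it has finitely many periodic sinks and sources \cite{Lia89}. Both results are recalled in \cite[Sections 2 and 3]{SGW14}. Since all critical elements are hyperbolic, only finitely many orbits have period below a given bound, and we can adjust the constants to include them.

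On a singular hyperbolic set, $N^s$ and $N^u$ are the projections of $E^{ss}$ and $E^{cu}$. Domination gives (\ref{Eq:dom}). Contraction and area expansion give (\ref{Eq:period}).
\end{proof}

Let $\Lambda$ be admissible, with isolating neighborhood $U$. In Sections 4 and 5, distances and bounds on derivatives refer to the {\em scaled metric} $|X|^{-2}\langle\cdot,\cdot\rangle$ on $U\setminus\Sing(X)$. In this metric $\psi_t$ is Liao's scaled linear Poincar\'e flow.

Near a hyperbolic singularity, $|X(x)|$ is comparable to the distance from $x$ to the singularity. After a dilation by $1/|X(x)|$ around $x$, the vector field is bounded in every $C^k$ norm, uniformly in $x$. So the scaled metric has bounded geometry, $X$ is a unit vector field with bounded derivatives of all orders, and each singularity becomes a cylindrical end. In particular, the volume of a ball of radius $t$ is at most $C(1+t)$.

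Let $K$ be the closure in $U\setminus\Sing(X)$ of the union of the periodic saddles of $\Lambda$. By (\ref{Eq:dom}), the splitting $N^s\oplus N^u$ extends continuously to the compact closure of $\{\RR X(x):x\in K\}$ in the projective tangent bundle, as a dominated splitting of the extended linear Poincar\'e flow \cite{LGW05}. The map $x\mapsto\RR X(x)$ is Lipschitz for the scaled metric. Hence the splitting is uniformly continuous on $K$, and its angle is bounded below.

We replace the norm on $N^s$ by $\int_0^\infty e^{\eta t}|\psi_tv|\,\|\psi_t|_{N^u}\|^{-1}dt$. This norm is equivalent to the old one and uniformly continuous, and it satisfies
\begin{equation}\label{Eq:adapted}
\|\psi_t|_{N^s(x)}\|\le e^{-\eta t}\|\psi_t|_{N^u(x)}\|\qquad(x\in K,\ t\ge0).
\end{equation}

Put $d_t(z,z')=\max_{0\le r\le t}d(\phi_rz,\phi_rz')$.

\begin{Lemma}\label{Lem:sing}
For all $\delta,\varepsilon>0$ there are a neighborhood $V$ of $\Sing(X)\cap\Lambda$ and a constant $C$ with the following property. For every ball $B$ of radius $1$ and every $t\ge0$, the set $\{z\in B:\phi_{[0,t]}(z)\subset V\}$ is covered by at most $Ce^{\delta t}$ sets of $d_t$-diameter at most $\varepsilon$.
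\end{Lemma}

\begin{proof}
We may assume that $\varepsilon$ is small. Consider first the linear flow of $DX(\sigma)$ on $\RR^3\setminus\{0\}$, for a singularity $\sigma$. Homotheties are isometries of its scaled metric and commute with the flow. So the flow descends to the compact quotient by $x\sim2x$. There it is an extension, by circle rotations, of a linear flow on the sphere of directions. The latter has zero topological entropy, and so does the extension \cite{Bow71}. Thus for some large $t_1$, every ball of radius $2\varepsilon$ is covered by at most $e^{\delta t_1}$ sets of $d_{t_1}$-diameter at most $\varepsilon/2$.

Close to $\sigma$, the flow up to time $t_1$ and the metric are uniformly close to this model. So every set of diameter at most $\varepsilon$ close to $\sigma$ is covered by at most $e^{\delta t_1}$ sets of $d_{t_1}$-diameter at most $\varepsilon$. Applying this at the times $0,t_1,2t_1,\dots$ proves the lemma.
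\end{proof}

\subsection{Geometric Lorenz attractors}

A {\em geometric Lorenz attractor} $\Lambda$ is the maximal invariant set in the trapping region of the model of \cite{ABS77,GuW79}, or of a $C^1$ small perturbation of it. It is singular hyperbolic and contains one singularity $\sigma$. There is a cross-section $\Sigma=[-1,1]^2$, with coordinates $(x,y)$, that meets every periodic orbit of $\Lambda$. We have $\Lambda\cap\Sigma\subset{\rm int}\,\Sigma$, and $\ell=\{x=0\}$ lies in $W^s(\sigma)$. We use the following standard properties, which persist under perturbation (see \cite[Chapter 3]{ArP10}).

\begin{enumerate}
\item[(L1)] The return map $R$ is smooth on $\Sigma\setminus\ell$, and the closure of its image lies in ${\rm int}\,\Sigma$. As $x\to0^\pm$, $R(x,y)$ tends uniformly to the point $c^\pm$ where a branch of $W^u(\sigma)$ first meets $\Sigma$. The return time is comparable to $1+|\log|x||$.
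\item[(L2)] The derivative $DR$ preserves the half-cone $\{|v_y|\le v_x\}$, and on it multiplies $v_x$ by at least $\max(\lambda,c|x|^{-\alpha})$. Here $\lambda>1$ and $0<\alpha<1$ are constants.
\item[(L3)] The map $R$ preserves a continuous foliation by contracted curves, transverse to the cone, of which $\ell$ is a leaf. The quotient map $f$ is continuous and increasing on each side of $0$, and every nontrivial interval has an iterate that contains $0$.
\end{enumerate}

Consequently the periodic points of $R$ correspond bijectively to those of $f$. Each one is determined by its {\em itinerary}, the sequence of signs of $x$ along its orbit.

\subsection{Extension of analytic functions}

We need two results of Hartogs type.

\begin{Theorem}\label{Thm:Hartogs}
Let $G_0\subset G$ and $\Omega$ be domains in $\CC$, and let $F$ be meromorphic on $G_0\times\Omega$.
\begin{enumerate}
\item Suppose that $E\subset\Omega$ is not polar and that, for each $u\in E$, the restriction $F(\cdot,u)$ is well defined and extends meromorphically to $G$. Then for some $u_1\in E$, $F$ extends meromorphically to a neighborhood of $G\times\{u_1\}$.
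\item Suppose that $G$ is a disc centered at $iy\in i\RR$ and $G_0$ is its right half. If $F$ extends meromorphically through one point of $\{iy\}\times\Omega$, then it does so through every such point.
\end{enumerate}
\end{Theorem}

Item 1 is Rothstein's theorem \cite{Rot50}, in the form given in \cite{JaP03}, applied to the locally regular points of $E$. Intervals are not polar, and a countable union of polar sets is polar.

Item 2 follows from the cross theorem \cite{JaP11}. After shrinking $G$, the function $F$ is meromorphic on $(G_0\times\Omega)\cup(G\times\Omega_1)$ for some disc $\Omega_1\subset\Omega$. The envelope of holomorphy of this set is $\{\omega_{G_0,G}(s)+\omega_{\Omega_1,\Omega}(u)<1\}$, where $\omega$ is the relative extremal function. It contains $\{iy\}\times\Omega$, because $\omega_{G_0,G}(iy)=0$ and $\omega_{\Omega_1,\Omega}<1$. Finally, meromorphic functions extend to the envelope of holomorphy \cite{KaS67}.

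We also use Tur\'an's lemma (see \cite{Naz94}). If $P(t)=\sum_{j=1}^Na_je^{i\lambda_jt}$ with $\lambda_j\in\RR$, and $I\subset J$ are intervals, then
\begin{equation}\label{Eq:Turan}
\sup_J|P|\le(C|J|/|I|)^{N}\sup_I|P|
\end{equation}
with an absolute constant $C$.

\section{Reduction of the main theorems to two technical results}

Let $\Sigma$ be a compact surface transverse to $X$, possibly empty, with $\Lambda\cap\Sigma\subset{\rm int}\,\Sigma$. For $g\in C^\infty(\Sigma,\CC)$ put
$$
g(\gamma)=\prod_{p\in\gamma\cap\Sigma}g(p),\qquad
\zeta_\Lambda(s;g)=\prod_{\gamma\subset\Lambda}\bigl(1-g(\gamma)e^{-s\pi(\gamma)}\bigr)^{-1}.
$$
The first technical result is a weighted form of Theorems A and B.

\begin{Theorem}\label{Thm:weighted}
Let $\Lambda$ be admissible. Let $u\mapsto g_u$ be a holomorphic map from a domain $\Omega\subset\CC$ to $C^\infty(\Sigma,\CC)$, with $|g_u|\le1$. Then $\zeta_\Lambda(s;g_u)$ converges absolutely for $\Re s$ large, uniformly in $u$, and extends meromorphically to $\{\Re s>0\}\times\Omega$.
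\end{Theorem}

For a geometric Lorenz attractor, at most $2^n$ periodic orbits cross $\Sigma$ exactly $n$ times, and the return time is bounded below. So there is $s_0$, locally independent of the vector field, such that the product converges uniformly on $\Re s\ge s_0$. A {\em test rectangle} is a set
$$
G=\{-r<\Re s<s_0+1,\ |\Im s-y|<r\},\qquad 0<r<|y|.
$$

\begin{Theorem}\label{Thm:loop}
Let $\Lambda$ be a geometric Lorenz attractor of $X$. Assume that the branch of $W^u(\sigma)$ through $c^+$ is homoclinic, and let $G$ be a test rectangle. Then every $C^\infty$ neighborhood of $X$ contains a time change of $X$ for which $\zeta_\Lambda$ has no meromorphic continuation to $G$.
\end{Theorem}

\medskip\noindent{\bf Proof of Theorems A and B.} Apply Lemma \ref{Lem:admissible}, and Theorem \ref{Thm:weighted} with $\Sigma$ empty. The classical Lorenz attractor is an isolated singular hyperbolic set by Tucker's theorem \cite{Tuc02} (see also \cite{MPP04}). \hfill$\Box$

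\medskip\noindent{\bf Proof of Theorem C.} It suffices to work in an open subset ${\cal O}\subset{\cal L}$ on which $s_0$ is fixed. The periodic orbits with period below a given bound are hyperbolic and finite in number. Hence, for $\Re s\ge s_0$, the value $\zeta_\Lambda(s)$ depends continuously on $X\in{\cal O}$.

For a test rectangle $G$ and an integer $k$, let ${\cal E}(G,k)$ be the set of $X\in{\cal O}$ with the following property: there is a monic polynomial $P$ of degree at most $k$, with zeros in $\overline G$, such that $P\zeta_\Lambda$ extends to a holomorphic function on $G$ bounded by $k$. By Montel's theorem, ${\cal E}(G,k)$ is closed.

Suppose that $\zeta_\Lambda$ extends through some point of the imaginary axis. By Theorem B it is then meromorphic near the closure of a test rectangle with rational $r$ and $y$. So $X$ belongs to one of countably many sets ${\cal E}(G,k)$. By Theorem \ref{Thm:loop} and the following claim, these sets have empty interior.

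\begin{Claim}
The vector fields for which the branch through $c^+$ is homoclinic are $C^\infty$ dense in ${\cal O}$.
\end{Claim}

\begin{proof}[Proof of Claim]
By perturbing $X$ in a thin flow box just before $\Sigma$, we get a smooth family $X_\varepsilon$ with return maps $R_\varepsilon=R+(\varepsilon,0)$. Suppose that no $\varepsilon\in[0,\varepsilon_0]$ gives a homoclinic branch. Then the curves $p_n(\varepsilon)=R_\varepsilon^n(c^++(\varepsilon,0))$ are defined and smooth on $[0,\varepsilon_0]$, and
$$
p_0'=(1,0),\qquad p_{n+1}'=DR\,p_n'+(1,0).
$$
By (L2), the first coordinate of $p_n'$ is at least $\lambda^n$. So $\lambda^n\varepsilon_0\le2$ for all $n$, which is false.
\end{proof}

Baire's theorem now proves Theorem C. \hfill$\Box$

\medskip\noindent{\bf Proof of Theorem D.} The geometric Lorenz model extends to a flow on a 3-ball that points inward on the boundary, and whose only chain recurrence outside the attractor consists of two hyperbolic singularities \cite[Chapter 3]{ArP10}. Take the gradient flow of a Morse function on $M$, and replace a neighborhood of a sink by this ball.

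For every $C^1$ nearby vector field, each critical element is either one of finitely many hyperbolic singularities or lies in the singular hyperbolic attractor. So all these vector fields are star vector fields, and $\zeta_X=\zeta_\Lambda$. Now apply Theorem C. \hfill$\Box$

\section{Analysis of periodic orbits}

In this section $\Lambda$ is admissible and we use the scaled metric. An {\em arc} is a finite orbit segment, given by its initial point and its duration.

\subsection{Labels and words}

\begin{Lemma}\label{Lem:sections}
There are $0<c_0<t_0$ and a uniformly locally finite family of disjoint discs, transverse to $X$ and of uniformly bounded geometry, such that:
\begin{enumerate}
\item two crossings of the discs by one orbit are at least $c_0$ apart in time;
\item every arc of $K$ of duration $t_0$ crosses the inner half of some disc;
\item an arc of duration $2t_0$ crosses each disc at most once.
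\end{enumerate}
\end{Lemma}

\begin{proof}
Take a small $r$, a maximal $r$-separated subset of $K$, and the normal discs of radius $4r$ at its points. Every point of $K$ reaches the inner half of one of them in a time between $-2r$ and $2r$. The number of discs within distance $20r$ of a given one is bounded independently of $r$. The flow time between two such discs varies only by $O(r^2)$. So we can push the discs along the flow, one after another and by times in $[0,r]$, so that item 1 holds with $c_0$ a small multiple of $r$. Take $t_0=5r$.
\end{proof}

The discs, $c_0$ and $t_0$ are now fixed. Let $0<\delta<\eta c_0/4$. The number $\rho>0$ below is chosen small in terms of $\delta$.

In the intersection of $K$ with the inner half of each disc, take a maximal $c\rho$-separated set. Denote the points so obtained by $z_l$, and call the indices $l$ {\em labels}. Around $z_l$ take coordinates $(x,y)$ on its disc, whose basis vectors at $z_l$ project along $X$ to unit vectors of $N^u$ and $N^s$. We use the maximum norm in these coordinates, and put $\Delta_l(r)=\{|x|,|y|\le r\}$. Choose functions $\chi_l\ge0$, supported in $\Delta_l(\rho)$ and with derivatives bounded uniformly in $l$, such that $\sum_l\chi_l\le1$, with equality at the points of $K$ in the inner halves.

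A pair $e=(l,l')$ is an {\em edge} if some arc of $K$ with duration in $(0,t_0]$ goes from $\Delta_l(\rho)$ to $\Delta_{l'}(\rho)$. Fix one such arc. Let $\lambda^u_e$ and $\lambda^s_e$ be the logarithms of the norms of the linear Poincar\'e flow along it, on $N^u$ and on $N^s$. These numbers are uniformly bounded, and by (\ref{Eq:adapted}),
\begin{equation}\label{Eq:gap}
\lambda^u_e-\lambda^s_e\ge\eta c_0>4\delta.
\end{equation}
The Poincar\'e map $f_e$ along the arc is defined on $\Delta_l(5\rho)$, and its inverse on $\Delta_{l'}(5\rho)$. Its flight time lies in $[c_0,2t_0]$. The map and the flight time are bounded in each $C^k$ norm, uniformly in $e$. By uniform continuity of the splitting,
\begin{equation}\label{Eq:diag}
Df_e={\rm diag}(\pm e^{\lambda^u_e},\pm e^{\lambda^s_e})+o(1)\qquad\hbox{as }\rho\to0,
\end{equation}
uniformly on these boxes and in $e$. For small $\rho$, the arcs of all the maps $f_e$ lie in $U$ and miss the periodic sinks and sources.

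A {\em word} with $n$ steps is a sequence $l_0,\dots,l_n$ in which each $e_i=(l_i,l_{i+1})$ is an edge. An arc {\em follows} the word if it consists of successive arcs of the maps $f_{e_i}$ between points $p_i\in\Delta_{l_i}(5\rho)$. It {\em realizes} the word if moreover $p_i\in\Delta_{l_i}(\rho)$ for all $i$. Define $S^u_0=S^s_0=0$ and
$$
S^u_{i+1}-S^u_i=\lambda^u_{e_i}-2\delta,\qquad S^s_{i+1}-S^s_i=\lambda^s_{e_i}+2\delta.
$$
By (\ref{Eq:gap}), $S^u-S^s$ is increasing. We use the same definitions for bi-infinite words.

\begin{Definition}
An index $i$ is a {\em $u$-record} if $S^u_j\le S^u_i$ for all $j\le i$. It is an {\em $s$-record} if $S^s_j\le S^s_i$ for all $j\ge i$. It is a {\em Pliss index} if it is both. A {\em Pliss word} is a word with $n\ge1$ steps for which $0$ and $n$ are Pliss indices.
\end{Definition}

Two facts follow at once from the definition. In a concatenation of Pliss words, the junctions are Pliss indices. An index lying between two Pliss indices is a Pliss index of the whole word exactly when it is a Pliss index of the subword between them.

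\begin{Lemma}\label{Lem:Pliss}
If $p\le q$, $p$ is a $u$-record and $q$ is an $s$-record, then $[p,q]$ contains a Pliss index.
\end{Lemma}

\begin{proof}
Let $i$ maximize $S^u$ on $[p,q]$. It is a $u$-record because $p$ is one. For $i\le j\le q$ we have $S^s_j-S^s_i\le S^u_j-S^u_i\le0$. So it is an $s$-record because $q$ is one.
\end{proof}

\subsection{The branch of a Pliss word}

Let $Q=[-2\rho,2\rho]^2$ and $\theta=e^{-\delta}$.

\begin{Lemma}\label{Lem:branch}
Suppose that a Pliss word is realized by some arc. Then for each $(x',y)\in Q$ there is a unique arc following the word whose final point has first coordinate $x'$ and whose initial point has second coordinate $y$.

Denote its initial point by $(A(x',y),y)$ and its final point by $(x',B(x',y))$. Then $(A,B)$ is $\theta$-Lipschitz. Moreover $A$, $B$ and all the intermediate points are bounded in each $C^k$ norm, as functions of $(x',y)$, independently of the word.
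\end{Lemma}

\begin{proof}
Let $p_0,\dots,p_n$ be the points of the realizing arc. Define
$$
\log\kappa_i=\max(S^u_i-S^u_n,\ S^s_i-S^s_0).
$$
Since the word is a Pliss word, $\kappa_i\le1$ and $\kappa_0=\kappa_n=1$. An increment of the maximum of two sequences lies between their increments, so
$$
\lambda^s_{e_i}+2\delta\le\log(\kappa_{i+1}/\kappa_i)\le\lambda^u_{e_i}-2\delta.
$$
Consider the rescaled maps $h_i(w)=\kappa_{i+1}^{-1}(f_{e_i}(p_i+\kappa_iw)-p_{i+1})$ on $\{|w|\le3\rho\}$. They fix $0$ and are uniformly bounded in each $C^k$ norm. By (\ref{Eq:diag}), $Dh_i$ is close to a diagonal matrix whose first entry has modulus at least $e^{2\delta}$ and whose second entry has modulus at most $e^{-2\delta}$. Hence, writing $w_i=(\xi_i,\upsilon_i)$, the equation $w_{i+1}=h_i(w_i)$ is equivalent to
$$
(\xi_i,\upsilon_{i+1})=\Psi_i(\xi_{i+1},\upsilon_i),
$$
where $\Psi_i$ is a $\theta$-Lipschitz map of the square $[-3\rho,3\rho]^2$, fixes $0$, and is uniformly bounded in each $C^k$ norm.

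Prescribing $(x',y)\in Q$ means prescribing $\xi_n$ and $\upsilon_0$ in $[-3\rho,3\rho]$. The contraction principle in the supremum norm gives a solution with $|w_i|\le3\rho$. It also gives the Lipschitz bound, and the implicit function theorem gives $C^k$ bounds independent of $n$.

For uniqueness, take any two arcs that follow the word. The differences of their points satisfy a linear recurrence whose matrices are averages of $Df_{e_i}$ over segments in the boxes. After division by $\kappa_i$, this recurrence is again a $\theta$-contraction in the mixed variables. So the differences vanish if the boundary data agree.
\end{proof}

The {\em branch} of the word is this family of arcs, parametrized by $Q$, together with the two end labels. Different words may have the same branch. In fact {\em two branches with the same end labels are equal or disjoint}. To see this, note that the arcs from $\Delta_l(5\rho)$ to $\Delta_{l'}(5\rho)$ form a surface, and that a branch is a smooth section over $Q$ of the map $(x',y)$ on this surface. That map is a local diffeomorphism along the section. So the set where two sections agree is open and closed in $Q$.

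\subsection{Counting branches}

Given a finite set $F$ of labels, a {\em cut} of a word is a Pliss index whose label belongs to $F$. The next lemma is the main estimate.

\begin{Lemma}\label{Lem:count}
One can choose $F$ and $C$ so that, for every label $l$ and every $n$, the realized Pliss words with $n$ steps that start at $l$ and have no interior cut have at most $Ce^{11\delta n}$ distinct branches.
\end{Lemma}

\begin{proof}
We divide each realizing arc into pieces and record finitely many data for each piece. The data include the number of steps and the two end labels. They will have the following property.
\begin{itemize}
\item[$(*)$] If two pieces have the same data, then the second arc follows the word of the first.
\end{itemize}
If all the data of two arcs agree, then the second arc follows the whole word of the first. By Lemma \ref{Lem:branch} it lies in the branch of the first, so the two branches coincide. It therefore suffices to count the data. Let $\varepsilon$ be small in terms of $\delta$ and $\rho$.

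\medskip\noindent{\em Elementary words.} Call a Pliss word {\em elementary} if it has no interior Pliss index. Consider one with $m$ steps. Let $p$ be the first index $\ge1$ with $S^u_p\ge S^u_0$, and $q$ the last index $\le m-1$ with $S^s_q\ge S^s_m$. Then $p$ is a $u$-record and $q$ is an $s$-record, so Lemma \ref{Lem:Pliss} forces $q<p$. Consequently
$$
\sum_{0\le j<i}\lambda^u_{e_j}\le2\delta i+C\quad(i\le p),\qquad
-\sum_{i\le j<m}\lambda^s_{e_j}\le2\delta(m-i)\quad(i\ge p).
$$
By (\ref{Eq:diag}), $\|Df_e\|\le e^{\lambda^u_e+\delta}$ and $\|Df_e^{-1}\|\le e^{-\lambda^s_e+\delta}$ on the boxes. Thus nearby orbits separate at a rate at most $3\delta$ per step, going forward from $0$ to $p$ and going backward from $m$ to $p$.

We divide the arc at $p$. For the first piece, record also its initial point up to $\varepsilon e^{-4\delta p}$ and its duration up to $\varepsilon$. If a second piece has the same data, its orbit passes through the same boxes for $p$ steps. It reaches the last box within time $C\varepsilon<c_0$ of its own end. By item 1 of Lemma \ref{Lem:sections}, that crossing is its end. This proves $(*)$. The second piece is treated in the same way, using its final point.

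There are at most $Cm$ labels within reach of a given one in $m$ steps. So, for a given first label, an elementary word with $m$ steps has at most $Cm^6e^{8\delta m}$ possible data.

\medskip\noindent{\em Pieces near the singularities.} Let $V$ be given by Lemma \ref{Lem:sing} for $\delta/(2t_0)$ and $\varepsilon$. For a piece with $m$ steps contained in $V$, record its duration up to $\varepsilon$, and a set of the corresponding covering that contains its initial point. Two pieces with the same data stay within $C\varepsilon$ of each other, so $(*)$ holds. For a given first label there are at most $Ce^{2\delta m}$ possible data.

\medskip\noindent{\em Choice of $F$.} Let $L$ be a large integer, such that $Cm^6e^{8\delta m}\le e^{9\delta m}$ for $m\ge L$. The constants obtained so far do not depend on $L$. Let $F$ consist of all labels within distance $2t_0L+1$ of the compact set $U\setminus V$, where we take $V$ open.

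Split a word as in the statement at its Pliss indices into elementary words. If there is only one, the first count applies. Otherwise every elementary word has an end whose label is outside $F$. Hence each one with fewer than $L$ steps lies in $V$. Merge consecutive short ones into a single piece.

There remain at most $n/L$ long elementary words and at most $n/L+1$ pieces in $V$. For $L$ large, their lengths and types can be chosen in at most $Ce^{\delta n}$ ways, and $C^{n/L+1}\le Ce^{\delta n}$. The first label of each part is the last label of the previous one. Multiplying the counts gives $Ce^{11\delta n}$.
\end{proof}

A {\em block} is a Pliss word whose two end labels belong to $F$ and which has no interior cut. Let ${\cal B}$ be the set of branches of realized blocks. For $b\in{\cal B}$, fix one such block and let $n_b$ be its number of steps. By Lemma \ref{Lem:count},
\begin{equation}\label{Eq:count}
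\#\{b\in{\cal B}:n_b=n\}\le Ce^{11\delta n}.
\end{equation}

\section{Continuation of weighted zeta functions}

\subsection{A Fredholm determinant}

We first prove an abstract lemma. Let ${\cal B}$ be a countable set, each element of which has an initial and a final label in a finite set. Let $Q\subset(-1,1)^2$ be a closed square and $\theta<1$. Suppose that for each $b\in{\cal B}$ we are given:
\begin{itemize}
\item a map $(A_b,B_b):Q\to[-1,1]^2$ that is $\theta$-Lipschitz in the maximum norm and bounded in each $C^k$ norm, uniformly in $b$;
\item a smooth function $W_b$ with values in the square matrices of a fixed size and with support in ${\rm int}\,Q$. It depends holomorphically on a parameter $\omega$ in a domain of $\CC^2$, and $\sum_b\|W_b\|_{C^k}$ converges locally uniformly in $\omega$ for every $k$.
\end{itemize}
A {\em cycle} is a sequence $(b_i)_{i\in\ZZ/m\ZZ}$ in which the final label of $b_i$ is the initial label of $b_{i+1}$. For a cycle, consider the system
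\begin{equation}\label{Eq:cycle}
x_i=A_{b_i}(x_{i+1},y_i),\qquad y_{i+1}=B_{b_i}(x_{i+1},y_i),\qquad(x_{i+1},y_i)\in Q.
\end{equation}
It has the form $\xi=\Psi(\xi)$ with $\Psi:Q^m\to\RR^{2m}$ a $\theta$-Lipschitz map. So it has at most one solution, and $J=\det(I-D\Psi)\ge(1-\theta)^{2m}$. Put
$$
t_m=\sum\frac{\tr\,(W_{b_{m-1}}\cdots W_{b_0})}{J}.
$$
The sum is over the cycles of length $m$ that have a solution, and $W_{b_i}$ is evaluated at $(x_{i+1},y_i)$.

\begin{Lemma}\label{Lem:det}
The function $d(z,\omega)=\exp\bigl(-\sum_{m\ge1}t_mz^m/m\bigr)$, defined for small $z$, extends holomorphically to all $z\in\CC$, jointly with $\omega$.
\end{Lemma}

\begin{proof}
All bounds below are locally uniform in $\omega$. For $\nu=(j,k)$ and $\nu'=(j',k')$ in $\ZZ^2$, put $|\nu|=|j|+|k|$ and
$$
T_b(\nu',\nu)=\frac1{4\pi^2}\int_QW_b(x',y)\,e^{i(jA_b+k'B_b-j'x'-ky)}\,dx'dy.
$$
Let $T=\sum_bT_b$, regarded as an infinite matrix. It has further indices for the labels and the matrix entries. These take finitely many values and we suppress them.

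\medskip\noindent{\em Step 1: two kinds of transitions.} Fix $\theta<\theta'<1$. Call the transition $\nu\to\nu'$ {\em regular} if
$$
|j'|+|k|<\theta'(|j|+|k'|).
$$
Otherwise the gradient of the phase has $\ell^1$ norm at least
$$
|j'|+|k|-\theta(|j|+|k'|)\ge c(|\nu|+|\nu'|),
$$
and integration by parts gives
\begin{equation}\label{Eq:decay}
\sum_b|T_b(\nu',\nu)|\le C_p(1+|\nu|+|\nu'|)^{-p}\qquad\hbox{for every }p.
\end{equation}
For all transitions this sum is bounded. Write $T=N+H$, where $N$ contains the regular transitions and $H$ the others.

Adding the defining inequalities shows that no closed path consists of regular transitions only. It also shows that a path $\nu_0,\dots,\nu_m$ of regular transitions satisfies
\begin{equation}\label{Eq:path}
(1-\theta')\sum_{0<i<m}|\nu_i|\le|\nu_0|+|\nu_m|.
\end{equation}
Apply this to the subpaths $\nu_r,\dots,\nu_{m-r}$. We find that the sums $\sum_{r\le i\le m-r}|\nu_i|$ decrease at least by the factor $2-\theta'$ when $r$ increases by one. Two consecutive $\nu_i$ cannot both vanish. Therefore
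\begin{equation}\label{Eq:log}
N^m(\nu',\nu)=0\quad\hbox{unless}\quad m\le C\log(2+|\nu|+|\nu'|),\qquad\hbox{and}\quad\tr N^m=0.
\end{equation}
By (\ref{Eq:path}), every frequency on an arbitrary path is bounded by a constant times the largest frequency at its ends or at its non-regular transitions. So, by (\ref{Eq:decay}), the sums that define the entries and the trace of any finite product of $N$ and $H$ converge absolutely.

\medskip\noindent{\em Step 2: traces and entries of $T^m$.} For a fixed cycle, the sum over all closed paths of frequencies is
$$
\sum_{\mu\in\ZZ^{2m}}\frac1{(2\pi)^{2m}}\int_{Q^m}\tr\,(W_{b_{m-1}}\cdots W_{b_0})\,e^{i\langle\mu,\Psi(\xi)-\xi\rangle}\,d\xi.
$$
The map $\Psi-{\rm id}$ is a diffeomorphism of $Q^m$ onto a subset of $(-\pi,\pi)^{2m}$. By Fourier inversion, the sum equals the contribution of this cycle to $t_m$. Hence $\tr T^m=t_m$.

The same computation applies to an entry of $T^m$, with $(x_m,y_0)$ held fixed and then integrated over $Q$. The Jacobian is again at least $(1-\theta)^{2m}$, so $|T^m(\nu',\nu)|\le C^m$.

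\medskip\noindent{\em Step 3: the determinant.} We have
$$
N^m=T^m-\sum_{i=0}^{m-1}N^iHT^{m-1-i},
$$
and the entries of $H$ are absolutely summable. By induction, $|N^m(\nu',\nu)|\le C_1^m$ for some $C_1$. Together with (\ref{Eq:log}), this shows that the entries of $\sum_{m\ge0}z^mN^m$ are polynomials in $z$, bounded by $C(2+|\nu|+|\nu'|)^q$. Here $q$ is bounded when $z$ stays in a bounded set.

By (\ref{Eq:decay}), the matrix $K_z=zH\sum_mz^mN^m$ satisfies
$$
|K_z(\nu',\nu)|\le C_p(1+|\nu'|)^{-p}(1+|\nu|)^q\qquad\hbox{for every }p.
$$
After conjugation by the diagonal matrix $(1+|\nu|)^{q+3}$, its entries are absolutely summable, so it is of trace class on $\ell^2$. The determinant $\det(I-K_z)$ does not depend on this conjugation, and it is holomorphic in $(z,\omega)$. For small $z$, expanding $(N+H)^m$ and using the cyclicity of the trace gives
$$
-\log\det(I-K_z)=\sum_{r\ge1}\frac{\tr K_z^r}{r}=\sum_{m\ge1}\frac{z^m}{m}(\tr T^m-\tr N^m)=\sum_{m\ge1}\frac{t_mz^m}{m}.
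$$
So $d=\det(I-K_z)$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:weighted}}

The periodic sinks and sources contribute finitely many meromorphic factors, so we discard them. A {\em closed orbit} is a pair $(\gamma,j)$, where $\gamma$ is a periodic saddle and $j\ge1$. We view it as the $j$-fold cover of $\gamma$. Then
\begin{equation}\label{Eq:logzeta}
\log\zeta_\Lambda(s;g_u)=\sum_{(\gamma,j)}\frac1j\,g_u(\gamma)^je^{-sj\pi(\gamma)}.
\end{equation}
Fix $\delta$ and the objects constructed in Section 4. We shall prove the continuation to $\Re s>11\delta/c_0$. This suffices, because $c_0$ does not depend on $\delta$.

\medskip\noindent{\em Step 1: random labels.} The {\em sites} of an arc or of a closed orbit are its crossings with the discs. Give each site $p$, independently, the label $l$ with probability $\chi_l(p)$, and no label with the remaining probability.

On a closed orbit, the labelled sites form a cyclic word, by item 2 of Lemma \ref{Lem:sections}. We extend it periodically. If it has $n$ steps per period, then $j\pi(\gamma)\ge c_0n$. By (\ref{Eq:period}) and (\ref{Eq:diag}), over one period $S^u$ increases, and $S^s$ decreases, by at least $(\eta c_0-3\delta)n>0$. So there are $u$-records and $s$-records, and Lemma \ref{Lem:Pliss} gives a Pliss index.

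Let $P(\gamma,j)$ be the probability that there is at least one cut. By the two facts stated before Lemma \ref{Lem:Pliss}, a nonempty set of labelled sites is the set of all cuts if and only if the words between its consecutive elements are blocks.

\medskip\noindent{\em Step 2: orbits without cuts.} Suppose that $P(\gamma,j)<1$. Choose a labelling without cuts and open it at a Pliss index. We get a realized Pliss word with no interior cut, say with $n$ steps.

Small neighborhoods of the singularities contain no periodic orbit. So the first label lies within distance $2t_0n$ of a fixed compact set, and has at most $Cn$ possible values. A branch contains at most one arc whose two ends coincide, because $(A,B)$ is a contraction. By Lemma \ref{Lem:count}, at most $Cne^{11\delta n}$ closed orbits arise in this way for each $n$. Hence
$$
E(s,u)=\sum_{(\gamma,j)}\frac{1-P(\gamma,j)}{j}\,g_u(\gamma)^je^{-sj\pi(\gamma)}
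$$
converges absolutely and is holomorphic for $\Re s>11\delta/c_0$.

\medskip\noindent{\em Step 3: weights on the branches.} Let $b\in{\cal B}$ have end labels $l$ and $l'$. For the arc of $b$ with parameter $(x',y)\in Q$, define three quantities.

First, $\tau_b$ is its duration. It is at least $c_0n_b$.

Second, $P_b$ is the probability that the first site gets the label $l$, and that the labels of the arc, with $l'$ assigned to its last site, form a block. Locally on $Q$ we can list the relevant sites. Then $P_b$ is a sum, over a fixed set of assignments, of products with one factor $\chi_{l''}(p)$ or $1-\sum_{l''}\chi_{l''}(p)$ for each site $p$ except the last. There are at most $Cn_b$ sites, and their positions have bounded derivatives by Lemma \ref{Lem:branch}. A derivative of order $k$ falls on at most $k$ sites. At each of these only boundedly many labels are possible, and at each of the others the factors are nonnegative with sum $1$. Thus $\|P_b\|_{C^k}\le C_kn_b^k$.

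Third, $G_b$ is the product of the values of $g_u$ at the crossings of $\Sigma$. To avoid crossings at the ends, choose for each $l\in F$ a time $r_l\in[0,c_0/2]$ such that $\phi_{r_l}(\Delta_l(5\rho))$ misses $\Sigma$, and count the crossings at times in $(r_l,\tau_b+r_{l'})$. For small $\rho$ such times $r_l$ exist, and all crossings are interior to $\Sigma$.

Let $\vartheta$ be a smooth function supported in $(-2\rho,2\rho)$ and equal to $1$ on $[-\rho,\rho]$. Put
$$
w_b=\vartheta(x')\,P_b\,G_b\,e^{-s\tau_b}.
$$
The support of $w_b$ lies in ${\rm int}\,Q$, because $P_b$ contains the factor $\chi_l$. The duration is a sum of $n_b$ terms with bounded derivatives. The function $G_b$ is a product of at most $Cn_b$ factors of modulus at most $1$, with bounded derivatives. Therefore, locally uniformly in $(s,u)$ with $\Re s>0$,
$$
\|w_b\|_{C^k}\le C_kn_b^ke^{-c_0n_b\Re s}.
$$
By (\ref{Eq:count}), $\sum_b\|w_b\|_{C^k}$ converges locally uniformly for $\Re s>11\delta/c_0$ and every $k$. Also, $\sum_b\sup|w_b|\to0$ as $\Re s\to+\infty$, uniformly in $u$ and $\Im s$.

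\medskip\noindent{\em Step 4: orbits with cuts.} Let $(A_b,B_b)$ be the maps given by Lemma \ref{Lem:branch}. A solution of (\ref{Eq:cycle}) is a closed orbit of the flow, with $m$ marked and labelled sites, one of which is chosen as the first. This orbit stays in $U$, so it lies in $\Lambda$. It is not a sink or a source, so it is a saddle.

By independence and Step 1, $\prod_iw_{b_i}$ equals $g_u(\gamma)^je^{-sj\pi(\gamma)}$ times the probability that the marked sites have the given labels and are exactly the cuts. Conversely, every configuration of cuts with positive probability, together with a choice of the first cut, determines a unique cycle of branches. This is because branches with the same end labels are equal or disjoint.

There are $m$ choices of the first cut, and the $j$ deck transformations of the closed orbit give the same solution. Summing, we obtain
\begin{equation}\label{Eq:renewal}
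\sum_{m\ge1}\frac1m\sum_{\rm cycles}\ \prod_iw_{b_i}=\sum_{(\gamma,j)}\frac{P(\gamma,j)}{j}\,g_u(\gamma)^je^{-sj\pi(\gamma)}.
\end{equation}
For $g=1$ and large real $s$, all terms are nonnegative and the left side is finite. With Step 2, this proves that (\ref{Eq:logzeta}) converges absolutely for $\Re s$ large. It also justifies the rearrangement in general.

\medskip\noindent{\em Step 5: removing the Jacobian.} Denote by $A_1,A_2,B_1,B_2$ the partial derivatives of $A_b$ and $B_b$ with respect to $x'$ and $y$. The Poincar\'e map of the branch has derivative $Z_b/A_1$, with determinant $B_2/A_1$, where
$$
Z_b=\begin{pmatrix}1&-A_2\\ B_1&A_1B_2-A_2B_1\end{pmatrix}.
$$
For a solution of (\ref{Eq:cycle}), let $D$ be the product of these derivatives around the cycle. Row operations transform the linearized system into the cyclic system for the Poincar\'e maps. They give $J=\pm\det(I-D)\prod A_1$, with a sign depending only on $m$. The diagonal case $J=(1-\prod A_1)(1-\prod B_2)$ shows that the sign is negative. Hence
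$$
J=\tr\,(Z_{b_{m-1}}\cdots Z_{b_0})-\prod A_1-\prod B_2.
$$
After dividing all coordinates by $5\rho$, we apply Lemma \ref{Lem:det} with $\omega=(s,u)$ to each of the three weights
$$
W^{(0)}_b=w_bA_1,\qquad W^{(1)}_b=w_bZ_b,\qquad W^{(2)}_b=w_bB_2.
$$
Let $d_0,d_1,d_2$ be the resulting determinants at $z=1$. They are holomorphic on $\{\Re s>11\delta/c_0\}\times\Omega$. The formula for $J$ gives
$$
t^{(1)}_m-t^{(0)}_m-t^{(2)}_m=\sum_{\rm cycles}\ \prod_iw_{b_i}.
$$
For $\Re s$ large, the series defining the determinants converge at $z=1$. In particular $d_1\not\equiv0$. By (\ref{Eq:logzeta}) and (\ref{Eq:renewal}),
$$
\zeta_\Lambda(s;g_u)=e^{E(s,u)}\,\frac{d_0(s,u)\,d_2(s,u)}{d_1(s,u)}.
$$
The right side is meromorphic for $\Re s>11\delta/c_0$. This proves Theorem \ref{Thm:weighted}. \hfill$\Box$

\section{Zeta functions near a homoclinic loop}

In this section $X$ and $\Lambda$ are as in Theorem \ref{Thm:loop}, and $\Sigma$ is the cross-section of Section 2.2. We first isolate a sparse family of periodic orbits.

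\begin{Lemma}\label{Lem:sparse}
There are a smooth function $\chi:\Sigma\to[0,1]$ and an integer $m\ge1$ with the following property. Put $g_v=\chi+v(1-\chi)$. Then the coefficient of $v^m$ in $\log\zeta_\Lambda(s;g_v)$ is a Dirichlet series $D(s)=\sum_na_ne^{-sT_n}$ with $T_n>0$ and
$$
0\le a_n\le1,\qquad\limsup a_n>0,\qquad\#\{n:T_n\le T\}=O((\log T)^m).
$$
\end{Lemma}

\begin{proof}
Let $c_1=c^+,c_2,\dots,c_k$ be the successive points of the loop in $\Sigma$. Only $c_k$ lies on $\ell$. The point $c^-$ is not on the loop. Choose small disjoint neighborhoods $N_i$ of $c_i$, and let $\chi$ be supported in their union and equal to $1$ near each $c_i$.

If the neighborhoods are small, an orbit that stays in their union goes from $N_i$ to $N_{i+1}$ for $i<k$, and from $N_k\cap\{x>0\}$ to $N_1$. The set $N_k\cap\{x<0\}$ is mapped outside the union.

Let $p\in N_k$ have first coordinate $x(p)>0$. The horizontal segment from $\ell$ to $p$ is mapped by $R^k$ to a curve that starts at $c_k$ and is tangent to the half-cone. By (L2), if $N_k$ is small,
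$$
x(R^kp)\ge c\int_0^{x(p)}r^{-\alpha}\,dr\ge x(p)^{1-\alpha/2}.
$$
So no periodic orbit has all its crossings in $\supp\chi$. Moreover, suppose an orbit makes $r$ consecutive turns in $\supp\chi$. Then $|\log x|\ge c(1-\alpha/2)^{-r}$ at the first turn. By (L1), a run of consecutive crossings in $\supp\chi$ with duration at most $T$ therefore has $O(\log T)$ crossings.

By (\ref{Eq:logzeta}), a closed orbit $(\gamma,j)$ contributes to $D(s)$ the term $a\,e^{-sj\pi(\gamma)}$, where $ja$ is the coefficient of $v^m$ in the polynomial $g_v(\gamma)^j$. This polynomial has nonnegative coefficients whose sum is $1$, and it has no constant term. So $0\le a\le1$. Also $a=0$ unless the closed orbit has at most $m$ crossings outside $\supp\chi$.

The itinerary of a run in $\supp\chi$ is determined by its length, the neighborhood in which it starts, and its last sign. Closed orbits are determined by their itineraries. So, for every $m$, the number of nonzero terms with $j\pi(\gamma)\le T$ is $O((\log T)^m)$.

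It remains to choose $m$. Take $a_*>0$ so small that $f^k$ is continuous and increasing on $(0,a_*]$, and that the next $k$ returns of every point on the corresponding leaves lie in $\{\chi=1\}$. We have $f^k(0^+)=0$. By (L3), no interval $(0,a)$ with $a\le a_*$ is mapped into itself by $f^k$. So the inverse branch $h$ of $f^k$ maps $(0,a_*]$ into itself, and $h^n\to0$ uniformly.

By (L3) there is $a\in(0,a_*)$ with $f^q(a)=0$ for some minimal $q$. An inverse branch $h_1$ of $f^q$ maps a small interval $(0,\varepsilon)$ into $(a,a_*)$. For each large $n$, the map $h_1h^n$ sends $[a,a_*]$ into itself, so it has a fixed point. This gives a closed orbit $(\gamma,j)$ with $q+kn$ crossings, at most $q$ of which lie outside $\{\chi=1\}$. Its polynomial has degree at most $q$, and $j\le q$. Hence for some $m\in\{1,\dots,q\}$, infinitely many of these closed orbits contribute a coefficient at least $1/q^2$.
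\end{proof}

The next lemma is a case of the classical gap theorems of Fabry type. We include a short proof, since the exponents $T_n$ need not be separated.

\begin{Lemma}\label{Lem:gap}
The imaginary axis is a natural boundary for $D(s)$.
\end{Lemma}

\begin{proof}
The series converges for $\Re s>0$. If it had a meromorphic continuation through some point of the axis, it would be holomorphic and bounded on a disc of radius $4r<1$ centered at some point $iy$. For $T$ large and $t\in\RR$, put
$$
P_T(t)=\sum_na_ne^{-(it+1/T)T_n}e^{-(T_n-T)^2/(2T)}.
$$
By the Gaussian integral,
$$
P_T(t)=\sqrt{\frac T{2\pi}}\int_\RR D(it+1/T+i\xi)\,e^{iT\xi-T\xi^2/2}\,d\xi.
$$
We have $|D|\le CT$ on the line $\Re s=1/T$. For $|t-y|\le r$, replace the segment $[-r,r]$ of the contour by the other three sides of the rectangle $[-r,r]+i[0,r]$. On the new contour $\Re(i\xi-\xi^2/2)\le-c<0$. So $|P_T(t)|\le Ce^{-cT}$ for $|t-y|\le r$.

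The terms with $T_n>2T$ contribute at most $Ce^{-cT}$ for all $t$. The remaining sum has $O((\log T)^m)$ terms. Applying (\ref{Eq:Turan}) to it, on an interval containing $0$ and $[y-r,y+r]$, we get $P_T(0)\to0$ as $T\to\infty$. But all terms of $P_T(0)$ are nonnegative, so $P_{T_n}(0)\ge a_n/e$. This contradicts $\limsup a_n>0$.
\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{Thm:loop}.} Suppose that, for all time changes close to $X$, the zeta function extends meromorphically to $G$. Let $y$ be the parameter of $G$, so that $iy\in G$ and $0\notin G$. All the weighted zeta functions below are those of $X$.

\medskip\noindent{\em Step 1: from time changes to complex weights.} Fix a real $v<1$ close to $1$. Then $0<g_v\le1$, and $\log g_v$ is $C^\infty$ small. Take a $C^\infty$ small function $h\ge0$, supported in a thin flow box after $\Sigma$, whose integral along the orbit of each $p\in\Lambda\cap\Sigma$ through the box is $-\log g_v(p)$. For $\varepsilon\in[0,1]$, the time change $X/(1+\varepsilon h)$ is close to $X$, and its zeta function is $\zeta_\Lambda(s;g_v^{s\varepsilon})$.

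By Theorem \ref{Thm:weighted}, the function $Z_v(s,u)=\zeta_\Lambda(s;g_v^u)$ is meromorphic on $\{\Re s>0,\ \Re u>0\}$. Let $G_0\subset G$ be a small disc in $\Re s>s_0$, and let $\Omega$ be a thin complex neighborhood of $E=(1/4,3/4)$. The function $Z_v(s,s\varepsilon)$ is holomorphic on $G_0\times\Omega$. By assumption it extends in $s$ to $G$ for every $\varepsilon\in E$. By item 1 of Theorem \ref{Thm:Hartogs}, it extends meromorphically to a neighborhood of $G\times\{\varepsilon_1\}$ for some $\varepsilon_1\in E$.

Since $0\notin G$, we may use $(s,u)=(s,s\varepsilon)$ as coordinates there. By the identity theorem, the extension agrees with $Z_v$ near the connected curve $\{(s,s\varepsilon_1):s\in G,\ \Re s>0\}$. So it agrees with $Z_v$ on the convex set where a small ball around $(iy,iy\varepsilon_1)$ meets $\{\Re s>0,\ \Re u>0\}$. This ball contains points $(iy,u_1)$ with $\Re u_1>0$.

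By item 2 of Theorem \ref{Thm:Hartogs}, applied to the half-plane $\Re u>0$, the function $Z_v$ extends through $(iy,1)$. The line $u=1$ is not contained in its zero set or its polar set, since $Z_v$ is holomorphic and nonzero for $\Re s$ large. We conclude that $\zeta_\Lambda(s;g_v)$ extends meromorphically through $iy$, for every real $v<1$ close to $1$.

\medskip\noindent{\em Step 2: from $v$ near $1$ to $v=0$.} For complex $v$ with $|v|<1$ we have $|g_v|\le1$. So $Z(s,v)=\zeta_\Lambda(s;g_v)$ is meromorphic on $\{\Re s>0\}\times\{|v|<1\}$, by Theorem \ref{Thm:weighted}.

Let $E_n$ be the set of $v$ for which $Z(\cdot,v)$ extends to the disc of radius $1/n$ around $iy$. By Step 1 the union of the $E_n$ contains an interval, so some $E_n$ is not polar. By item 1 of Theorem \ref{Thm:Hartogs}, $Z$ extends through some point $(iy,v_1)$. By item 2, it extends through $(iy,0)$.

As before, the line $v=0$ is not contained in the zero set or the polar set of $Z$. Therefore
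$$
D(s)=\frac1{m!}\,\partial_v^{m-1}\Bigl(\frac{\partial_vZ}{Z}\Bigr)(s,0)
$$
extends meromorphically through $iy$. This contradicts Lemma \ref{Lem:gap} and proves Theorem \ref{Thm:loop}. \hfill$\Box$

\end{document}
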